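\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\crps}{\mathrm{CRPS}}
\newcommand{\diff}{\,\mathrm{d}}

\begin{document}
\title{Learning and testing monotone distributions on the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor polynomial in $n$, the number of samples needed to learn a monotone distribution on $\{0,1\}^n$ within total variation distance $\eps\le 1/200$. It equals $\exp\{nH(1/2+\eps/(1+\eps^2))\}$, where $H$ is the binary entropy function, and is thus roughly $2^ne^{-2\eps^2n}$. Furthermore, monotonicity can be tested with $2^ne^{-c\eps^4n}$ samples. The best upper bounds known so far for both problems were of the form $2^{n-o(n)}$. Our proofs bound the total variation risk by the continuous ranked probability score (CRPS) of an isotonic conditional law, which splits into one problem about a random upper set for each threshold. We solve these problems with a spectral inequality for weighted subgraphs of the hypercube.
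\end{abstract}

\section{Introduction}

A probability distribution $p$ on $\{0,1\}^n$ is \emph{monotone} if changing a coordinate from zero to one never lowers the probability of a point. An arbitrary distribution on this set cannot be learned to a small constant accuracy in total variation from fewer than order $2^n$ independent samples, and it is natural to ask how much the order constraint saves. We show that the saving is exponential in $n$, and we find its exact rate. For $\eps\le1/200$, the optimal sample size for accuracy $\eps$ is
\[
\exp\Big\{nH\Big(\frac12+\frac{\eps}{1+\eps^2}\Big)+O(\log n)\Big\},
\]
where $H(q)=-q\log q-(1-q)\log(1-q)$, see Theorem \ref{thm:learning}.

On a totally ordered set, minimax estimation of monotone densities was studied by \citet{Birge}, and testing by \citet{BKR}. \citet{RS} considered uniformity testing for monotone distributions on the hypercube. The first learning algorithm on the hypercube with $o(2^n)$ samples is due to \citet{RV}. It uses $2^{n-\Theta_\eps(n^{1/5})}$ samples and also yields a test of monotonicity with $2^{n-o(n)}$ samples. In the other direction, \citet{AGPRY} show that testing requires $2^{(1-\Theta(\sqrt\eps)-o(1))n}$ samples. \citet{CCRSW} list these as the best available bounds, and we know of no later improvement. They leave open whether either problem can be solved with $2^{(1-c)n}$ samples for some $c=c(\eps)>0$. Theorems \ref{thm:learning} and \ref{thm:testing} answer both questions affirmatively.

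Our use of thresholds parallels the construction of isotonic conditional laws by \citet{AZ}. They build a conditional law under an order constraint one threshold at a time, from conditional probabilities given a $\sigma$-lattice, and show that the result is threshold calibrated and minimizes the expected CRPS of \citet{MW}. In Section \ref{sec:reduction}, we treat the unknown probability $p(x)$ as the response and the point $x$, together with some side information about $p$, as the covariate. The CRPS of the resulting law dominates the total variation risk and can only decrease when information is added. This allows us to trade the side information for samples without losing a constant factor in the accuracy, by a chain rule argument as in \citet{YB}. Such a loss would change the exponent.

At a single threshold, one has to describe a random upper set with few bits. \citet{BT} approximate monotone Boolean functions by polynomials of low degree, using that they have few boundary edges. We use the same fact, relative to the size of the set. To reach the exact exponent, we adapt the description to the conditional law in Section \ref{sec:upper}, refining it until no short message is informative. This is an energy increment argument in the style of \citet{FK}, related to the pinning lemmas of \citet{Montanari} and \citet{RT}. The main step is to show that any correlation which remains between neighboring points costs more in entropy than it gains in error.

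For testing, we follow the principle of \citet{ADK} that approximation in $\chi^2$-divergence leads to a test. The approximation is again constructed threshold by threshold, see Section \ref{sec:testing}.

The two upper bounds are derived in Section \ref{sec:upper}. The lower bound and the auxiliary statements are proved in the appendix.

\section{Sample complexity of learning and testing}\label{sec:results}

Let $\XX=\{0,1\}^n$ carry the componentwise order, and let $|x|$ be the number of ones in $x$. An \emph{edge} is a pair $e=(x,y)$ in which $y$ is obtained from $x$ by changing one zero to one. A set $U\subseteq\XX$ is an \emph{upper set} if $\one_U$ is increasing. We write $\M$ for the family of monotone distributions on $\XX$, and
\[
\TV(p,Q)=\frac12\sum_x|p(x)-Q(x)|,\qquad \chi^2(p\,\|\,Q)=\sum_x\frac{p(x)^2}{Q(x)}-1.
\]
Logarithms are natural and $\|\cdot\|$ is the Euclidean norm. Estimators and tests may be randomized.

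\begin{defn}
Let $\eps\in(0,1)$.
\begin{enumerate}
\item $N_L(n,\eps)$ is the least $N$ for which there is an estimator $\hat p$, with values in the probability distributions on $\XX$ and based on $N$ independent samples from $p$, such that $\prob(\TV(\hat p,p)\le\eps)\ge2/3$ for all $p\in\M$.
\item $N_T(n,\eps)$ is the least $N$ for which there is a test based on $N$ independent samples from $p$ that, with probability at least $2/3$ in each case, accepts if $p\in\M$ and rejects if $\TV(p,p')\ge\eps$ for all $p'\in\M$.
\end{enumerate}
\end{defn}

Set
\[
q_\eps=\frac12+\frac{\eps}{1+\eps^2}=\frac{(1+\eps)^2}{2(1+\eps^2)},\qquad M_\eps=e^{nH(q_\eps)}.
\]
For $q=q_\eps$, direct calculation gives
\begin{equation}\label{eq:kappa}
\kappa:=\big(\sqrt q+\sqrt{1-q}\big)^2=\frac{2}{1+\eps^2},\qquad 2q-1=\kappa\eps .
\end{equation}
We also use the standard facts that, for $q\in(1/2,1)$,
\begin{equation}\label{eq:entropy}
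\tfrac12(2q-1)^2\le\log2-H(q)\le(2q-1)^2,\qquad \#\{x:|x|\ge qn\}\le e^{nH(q)}.
\end{equation}

\begin{exmp}\label{ex:layer}
Let $U$ consist of all points above the layer $|x|=qn$ and of a random fraction $s$ of this layer, and let $p$ be uniform on $U$. With much fewer than $\binom{n}{qn}$ samples, the random part of $U$ remains almost entirely unknown. The higher layers together are about $(1-q)/(2q-1)$ times as large as the layer itself, and the best possible error is about
\begin{equation}\label{eq:layer}
\frac{s(1-s)}{s+(1-q)/(2q-1)}.
\end{equation}
For $q=q_\eps$ and $s=(1-\eps)/2$, this expression equals $\eps$.
\end{exmp}

Our first result says that, for small $\eps$, no family of monotone distributions is substantially harder to learn than the one in Example \ref{ex:layer}.

\begin{thm}[Learning]\label{thm:learning}
For every $\eps\in(0,1)$ and all sufficiently large $n$,
\[
N_L(n,\eps)\ge n^{-4}M_\eps .
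\]
If $\eps\le1/200$, then, for all sufficiently large $n$, also
\[
N_L(n,\eps)\le n^{14}M_\eps ,
\]
and this bound is attained by an estimator with values in $\M$.
\end{thm}

\begin{rem}
Since $N_L(n,\eps)$ decreases in $\eps$, Theorem \ref{thm:learning} and \eqref{eq:entropy} give an absolute constant $c>0$ such that, for every $\eps\in(0,1)$ and large $n$,
\[
n^{-4}\,2^ne^{-4\eps^2n}\le N_L(n,\eps)\le 2^ne^{-c\eps^2n}.
\]
The upper bound carries over to estimating, within $\eps$, the distance of a monotone distribution from any given distribution. The constant $1/200$ is not optimized, and we do not know the full range of $\eps$ in which $H(q_\eps)$ is the exact exponent.
\end{rem}

A learning guarantee in total variation does not by itself yield a test with a comparable number of samples, because one still has to verify that the estimate is close to $p$. The next theorem therefore needs a separate argument.

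\begin{thm}[Testing]\label{thm:testing}
For every $\eps\in(0,1)$ and all sufficiently large $n$,
\[
N_T(n,\eps)\le 2^n\exp(-10^{-8}\eps^4n).
\]
\end{thm}

\begin{rem}
Together with the lower bound of \citet{AGPRY}, this places the saving in the exponent for testing between order $\eps^4$ and order $\sqrt\eps$. We do not determine its exact order. Both theorems concern sample size only, and we make no claim about running time.
\end{rem}

\section{Reduction to random upper sets}\label{sec:reduction}

\subsection{Isotonic conditional laws and the CRPS}

All random objects in this section take finitely many values. For a random upper set $U$ and a random element $W$, let $\pi(x)=\prob(x\in U\mid W)$. This is an increasing function of $x$. We define
\[
V(U\mid W)=\E\sum_x\pi(x)\{1-\pi(x)\}=\E\|\one_U-\pi\|^2 .
\]
Now let $h$ be a random, nonnegative, increasing function on $\XX$, and let $F_x$ be the conditional distribution function of $h(x)$ given $W$. Recall that $\crps(F,y)=\int(F(t)-\one_{\{y\le t\}})^2\diff t$. Since each $\{h>t\}$ is an upper set,
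\begin{equation}\label{eq:crps}
R(h\mid W):=\sum_x\E\,\crps\big(F_x,h(x)\big)=\int_0^\infty V\big(\{h>t\}\mid W\big)\diff t .
\end{equation}

\begin{rem}
Let $\xi$ be uniform on $\XX$ and independent of $(h,W)$. The events $\{\xi\in A(W)\}$, where each $A(w)$ is an upper set, form a $\sigma$-lattice. The ordinary conditional probabilities $1-F_\xi(t)$ are measurable with respect to it. Hence $F_\xi$ is the isotonic conditional law of $h(\xi)$ given this $\sigma$-lattice in the sense of \citet{AZ}, and $2^{-n}R(h\mid W)$ is the minimal expected CRPS. The next lemma combines the calibration and the optimality of this law.
\end{rem}

\begin{lem}\label{lem:crps}
If $W$ is a function of $W'$, then $V(U\mid W')\le V(U\mid W)$ for every random upper set $U$, and
\[
\frac12\,\E\sum_x\big|h(x)-\E(h(x)\mid W')\big|\le R(h\mid W).
\]
\end{lem}

\subsection{Trading side information for samples}

We reduce the number of thresholds by rounding. Let $t_j=(1+1/n)^j/(n2^n)$ for $j\ge0$, and let $J$ be the least index with $t_J\ge1$. For $n\ge3600$, we have $J\le n^2$. For $p\in\M$, let $p^+(x)$ be the smallest $t_j$ with $t_j\ge p(x)$. Then
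\begin{equation}\label{eq:round}
p^+=\sum_{j=0}^Jc_j\one_{U_j},\qquad p\le p^+,\qquad \sum_xp^+(x)=\sum_{j=0}^Jc_j|U_j|\le1+\frac2n,
\end{equation}
where $c_0=t_0$, $U_0=\XX$, and $c_j=t_j-t_{j-1}$, $U_j=\{p>t_{j-1}\}$ for $j\ge1$. The last bound holds because $p^+\le(1+1/n)p+t_0$.

A \emph{statistic} of a random object is a function of that object.

\begin{prop}\label{prop:side}
Let $L,r>0$. Suppose that every random $p\in\M$ with finitely many values has a statistic $W$ with at most $e^L$ values such that $R(p^+\mid W)\le r$. Then, for every $N\ge1$, there is an $\M$-valued estimator $\hat p$ based on $N$ samples with
\[
\sup_{p\in\M}\E_p\,\TV(\hat p,p)\le r+\frac2n+\sqrt{\frac{L}{2N}} .
\]
\end{prop}

It remains to find short statistics that make each $V(U_j\mid W)$ small compared with $\E|U_j|$.

\section{Short descriptions of random upper sets}\label{sec:upper}

\subsection{General construction}

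For a random upper set $U$, write $f=\one_U$ and $\pi=\E f$.

\begin{defn}
The law of $U$ is \emph{$(L,\gamma)$-stable} if $\E\|\E(f\mid Y)-\pi\|^2\le\gamma$ for every statistic $Y$ of $U$ with at most $e^L$ values.
\end{defn}

Any law can be split into pieces, most of which are stable.

\begin{lem}\label{lem:refine}
Suppose that $|U|=m$ almost surely. For all $L,\gamma>0$ and $T\in\mathbb N$, there is a statistic $W$ of $U$ with at most $e^{LT}$ values such that, with probability at least $1-m/(T\gamma)$, the conditional law of $U$ given $W$ is $(L,\gamma)$-stable.
\end{lem}

Stability restricts the correlation between neighbors. We call a symmetric, nonnegative matrix $A$ indexed by $\XX$ \emph{admissible on $X\subseteq\XX$} if $A(x,y)>0$ only when $x,y\in X$ differ in exactly one coordinate, and $\sum_yA(x,y)^2\le1$ for all $x$.

\begin{lem}\label{lem:spectral}
Let $n\ge2$, and let the law of $U$ be $(L,\gamma)$-stable with $\gamma\ge1$. Let $A$ be admissible on $X$, and let $\lambda\ge\sqrt2$ satisfy $8n|X|e^{-\lambda^2/2}\le L$. Then, for every $b>0$, every $u:\XX\to[0,b]$ and $g=u\,(f-\pi)$,
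\[
\E\langle g,Ag\rangle\le\lambda\,\E\|g\|^2+2\sqrt n\,b^2\gamma .
\]
\end{lem}

The freedom to choose $X$ is essential, since it lets $\lambda$ depend on the size of $U$ rather than on the size of $\XX$. The last tool is an entropy bound. It says in particular that large upper sets have small boundary relative to their size.

\begin{lem}\label{lem:level}
Let $q\in(1/2,1)$, $\Lambda=\log\{q/(1-q)\}$ and $\delta\ge0$. If a nonzero function $\omega:\XX\to[0,\infty)$ satisfies $\sum_x\omega(x)\ge e^{n(H(q)+\delta)}\max_x\omega(x)$, then
\[
\sum_{e=(x,y)}\{\omega(y)-\omega(x)\}\le n\Big(2q-1-\frac{2\delta}{\Lambda}\Big)\sum_x\omega(x).
\]
\end{lem}

\subsection{Conditional variances and learning}

The following bound matches Example \ref{ex:layer}.

\begin{prop}\label{prop:variance}
Let $\eps\in(0,1/200]$ and $n\ge3600$. Every random upper set $U$ has a statistic $W$ with at most $\exp(2n^6M_\eps)$ values such that
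\[
V(U\mid W)\le\Big(\eps+\frac4n\Big)\E|U| .
\]
\end{prop}

We indicate the idea. Along an edge $(x,y)$, monotonicity forces the covariance of $f(x)$ and $f(y)$ to be $\pi(x)\{1-\pi(y)\}$. If all these covariances vanish, every neighbor above an uncertain point is surely in $U$ and every neighbor below is surely not. Each unit of variance then creates at least $\kappa n$ boundary edges, apart from negligibly many points far from the middle layer. Lemma \ref{lem:level} allows at most $(2q-1)n|U|=\kappa\eps n|U|$ such edges, with $q=q_\eps$. If $|U|=e^{\delta n}M_\eps$, Lemma \ref{lem:spectral} shows that the covariances of a stable law lower the constant $\kappa$ by only $O(\delta)$. For small $\eps$, the term $2\delta/\Lambda$ in Lemma \ref{lem:level} compensates for this loss.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:learning}]
Let $n\ge3600$ be so large that $\eps'=\eps-9/n>0$. Consider a random $p\in\M$ with finitely many values. Apply Proposition \ref{prop:variance} with $\eps'$ to each $U_j$ in \eqref{eq:round}, and collect the resulting statistics in $W=(W_0,\dots,W_J)$. Then $W$ has at most $\exp(n^9M_{\eps'})$ values. By \eqref{eq:crps}, \eqref{eq:round} and Lemma \ref{lem:crps},
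\[
R(p^+\mid W)=\sum_jc_jV(U_j\mid W)\le\sum_jc_jV(U_j\mid W_j)\le\Big(\eps'+\frac4n\Big)\Big(1+\frac2n\Big)\le\eps'+\frac5n .
\]
Proposition \ref{prop:side} with $N=\lceil n^{11}M_{\eps'}\rceil$ gives an $\M$-valued estimator whose expected error is at most $\eps'+8/n=\eps-1/n$ for every $p\in\M$.

Run this estimator on $n^2$ independent batches and average the outputs. The average lies in $\M$, and by convexity its error is at most the average of the $n^2$ errors. These are independent and lie in $[0,1]$. By Hoeffding's inequality, their average exceeds $\eps$ with probability at most $e^{-2}<1/3$.

Finally, $q_\eps-q_{\eps'}\le9/n$ and $|H'|\le5\eps$ on $[1/2,q_\eps]$. Hence $M_{\eps'}\le e^{45\eps}M_\eps\le2M_\eps$, and $n^2N\le n^{14}M_\eps$.
\end{proof}

\subsection{Approximation in $\chi^2$-divergence and testing}\label{sec:testing}

For testing, we need a single family of approximations that serves all upper sets. It is obtained by working with $\sqrt\pi$ in place of $\pi$.

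\begin{prop}\label{prop:cover}
Let $\beta\in(0,1/100]$, $q=(1+\beta)/2$ and $M=e^{nH(q)}$. For all sufficiently large $n$, there is a family $\mathcal W$ of at most $e^{nM}$ functions $\XX\to[0,\infty)$ with the following property. For every upper set $U$, some $\omega\in\mathcal W$ is positive on $U$ and satisfies
\begin{equation}\label{eq:cover}
\sum_{x\in\XX}\omega(x)+\sum_{x\in U}\frac1{\omega(x)}\le(2+100\beta)|U| .
\end{equation}
\end{prop}

We will compare $p$ with exponentially many candidates, so each comparison must fail very rarely. The next lemma is a variant of the coincidence test of \citet{Paninski}, combined with the splitting of points used by \citet{Goldreich}.

\begin{lem}\label{lem:identity}
Let $Q(x)=k_x/K$ be a distribution on $\XX$ with positive integers $k_x$, and let $2\le N\le K/2$. There is a test based on $N$ samples from $p$ that accepts if $\chi^2(p\,\|\,Q)\le\eps^2/32$ and rejects if $\TV(p,Q)\ge\eps/2$. In each case, it errs with probability at most $\exp\{-N^3\eps^4/(8192K^2)\}$.
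\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:testing}]
Apply Proposition \ref{prop:cover} with $\beta=\eps^2/4000$. For $p\in\M$, choose $\omega_j\in\mathcal W$ for each $U_j$ in \eqref{eq:round}, and put $Q_0=\sum_jc_j\omega_j$. This function is positive because $U_0=\XX$. By the Cauchy--Schwarz inequality,
\[
\frac{p(x)^2}{Q_0(x)}\le\frac{p^+(x)^2}{Q_0(x)}\le\sum_{j:\,x\in U_j}\frac{c_j}{\omega_j(x)} .
\]
Thus \eqref{eq:cover} and \eqref{eq:round} give $\sum_xQ_0(x)+\sum_xp(x)^2/Q_0(x)\le(2+100\beta)(1+2/n)$. The product of these two sums is at most the square of their mean. For the normalization $Q_1$ of $Q_0$, we obtain
\[
1+\chi^2(p\,\|\,Q_1)\le(1+50\beta)^2(1+2/n)^2 .
\]
Let $k_x=\lceil n2^nQ_1(x)\rceil$, $K=\sum_xk_x$ and $Q(x)=k_x/K$. Then $n2^n\le K\le(n+1)2^n$ and $Q\ge Q_1/(1+1/n)$. Since $(1+50\beta)^2<1+\eps^2/32$, we have $\chi^2(p\,\|\,Q)\le\eps^2/32$ for large $n$, uniformly in $p\in\M$.

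Let $\mathcal Q$ be the family of all $Q$ obtained in this way as $p$ ranges over $\M$. Each is determined by $(\omega_0,\dots,\omega_J)$, so $\log|\mathcal Q|\le2n^3M$. Each is within total variation distance $\eps/2$ of a member of $\M$, because $\TV\le\sqrt{\chi^2}/2$.

Draw $N=\lceil(n^74^nM)^{1/3}\rceil$ samples. By \eqref{eq:entropy}, $M\le2^ne^{-\beta^2n/2}$, so for large $n$,
\[
N\le2n^{7/3}\,2^ne^{-\beta^2n/6}\le2^n\exp(-10^{-8}\eps^4n)\le K/2 .
\]
Run the test of Lemma \ref{lem:identity} on these samples for every $Q\in\mathcal Q$, and accept if at least one of the tests accepts. For large $n$, each error probability in the lemma is at most $\exp(-n^4M)$.

If $p\in\M$, the test for its own $Q$ accepts with probability tending to one. If $p$ has distance at least $\eps$ from $\M$, then $\TV(p,Q)\ge\eps/2$ for all $Q\in\mathcal Q$, and the probability of acceptance is at most $\exp(2n^3M-n^4M)\to0$.
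\end{proof}

\begin{thebibliography}{18}

\bibitem[Acharya et~al.(2015)]{ADK}
J.~Acharya, C.~Daskalakis, and G.~Kamath.
Optimal testing for properties of distributions.
\emph{Adv. Neural Inf. Process. Syst.}, 28, 2015.

\bibitem[Aliakbarpour et~al.(2019)]{AGPRY}
M.~Aliakbarpour, T.~Gouleakis, J.~Peebles, R.~Rubinfeld, and A.~Yodpinyanee.
Towards testing monotonicity of distributions over general posets.
\emph{Conference on Learning Theory}, 2019.

\bibitem[Arnold and Ziegel(2023)]{AZ}
S.~Arnold and J.~Ziegel.
Isotonic conditional laws.
\emph{Preprint}, arXiv:2307.09032, 2023.

\bibitem[Batu et~al.(2004)]{BKR}
T.~Batu, R.~Kumar, and R.~Rubinfeld.
Sublinear algorithms for testing monotone and unimodal distributions.
\emph{ACM Symposium on Theory of Computing}, 2004.

\bibitem[Birg\'e(1987)]{Birge}
L.~Birg\'e.
Estimating a density under order restrictions: Nonasymptotic minimax risk.
\emph{Ann. Stat.}, 15:995--1012, 1987.

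\bibitem[Bshouty and Tamon(1996)]{BT}
N.~H. Bshouty and C.~Tamon.
On the Fourier spectrum of monotone functions.
\emph{J. ACM}, 43:747--770, 1996.

\bibitem[Chakrabarty et~al.(2025)]{CCRSW}
D.~Chakrabarty, X.~Chen, S.~Ristic, C.~Seshadhri, and E.~Waingarten.
Monotonicity testing of high-dimensional distributions with subcube conditioning.
\emph{Preprint}, arXiv:2502.16355, 2025.

\bibitem[Frieze and Kannan(1999)]{FK}
A.~Frieze and R.~Kannan.
Quick approximation to matrices and applications.
\emph{Combinatorica}, 19:175--220, 1999.

\bibitem[Goldreich(2016)]{Goldreich}
O.~Goldreich.
The uniform distribution is complete with respect to testing identity to a fixed distribution.
\emph{Electron. Colloq. Comput. Complex.}, TR16-015, 2016.

\bibitem[Matheson and Winkler(1976)]{MW}
J.~E. Matheson and R.~L. Winkler.
Scoring rules for continuous probability distributions.
\emph{Manag. Sci.}, 22:1087--1096, 1976.

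\bibitem[McDiarmid(1989)]{McD}
C.~McDiarmid.
On the method of bounded differences.
\emph{Surveys in Combinatorics}, 148--188, 1989.

\bibitem[Montanari(2008)]{Montanari}
A.~Montanari.
Estimating random variables from random sparse observations.
\emph{Eur. Trans. Telecommun.}, 19:385--403, 2008.

\bibitem[Paninski(2008)]{Paninski}
L.~Paninski.
A coincidence-based test for uniformity given very sparsely sampled discrete data.
\emph{IEEE Trans. Inf. Theory}, 54:4750--4755, 2008.

\bibitem[Raghavendra and Tan(2012)]{RT}
P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies.
\emph{ACM-SIAM Symposium on Discrete Algorithms}, 2012.

\bibitem[Rubinfeld and Servedio(2009)]{RS}
R.~Rubinfeld and R.~A. Servedio.
Testing monotone high-dimensional distributions.
\emph{Random Struct. Algorithms}, 34:24--44, 2009.

\bibitem[Rubinfeld and Vasilyan(2020)]{RV}
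R.~Rubinfeld and A.~Vasilyan.
Monotone probability distributions over the Boolean cube can be learned with sublinear samples.
\emph{Innovations in Theoretical Computer Science}, 2020.

\bibitem[Sion(1958)]{Sion}
M.~Sion.
On general minimax theorems.
\emph{Pacific J. Math.}, 8:171--176, 1958.

\bibitem[Yang and Barron(1999)]{YB}
Y.~Yang and A.~Barron.
Information-theoretic determination of minimax rates of convergence.
\emph{Ann. Stat.}, 27:1564--1599, 1999.

\end{thebibliography}

\appendix

\section{Proof of the lower bound in Theorem \ref{thm:learning}}

\begin{proof}
Write $q=q_\eps$ and $s=(1-\eps)/2$. Let $\ell=\lceil qn\rceil+1$ and $z=\ell/n$, so that $q+1/n\le z\le q+2/n$. Put $S=\binom n\ell$ and $a=\lfloor sS\rfloor$. Let $B$ be a uniformly random subset of size $a$ of the layer $\{|x|=\ell\}$. Let $p$ be uniform on the upper set $U=B\cup\{|x|>\ell\}$, whose size $m$ is not random. From layer $\ell$ on, each ratio of consecutive layer sizes is at most $(1-z)/z$. Hence
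\begin{equation}\label{eq:above}
m-a\le S\,\frac{1-z}{2z-1}.
\end{equation}

Consider an estimator $\hat p$ based on $N\le S/n^2$ samples, and condition on the samples and on its internal randomness. All sets $B$ consistent with the samples have the same likelihood. Therefore the unobserved part $B'$ of $B$ is a uniformly random subset, of given size, of the unobserved points of the layer. It contains each of them with probability at most $a/S\le s$.

Let $v(x)=\min\{\hat p(x),1/m\}$, $t=\sum_{|x|>\ell}v(x)$ and $Z=\sum_{x\in B'}v(x)$. Then $t\le1-a/m$ and
\[
1-\TV(\hat p,p)=\sum_{x\in U}v(x)\le t+Z+\frac Nm .
\]
The conditional mean of $Z$ is at most $s(1-t)$. The inclusion indicators are negatively correlated, so its conditional variance is at most $\sum_xv(x)^2\le1/m$. By Chebyshev's inequality, with probability at least $1-m^{-1/3}$,
\[
\TV(\hat p,p)\ge(1-s)(1-t)-\frac Nm-m^{-1/3}\ge(1-s)\frac am-\frac Nm-m^{-1/3}.
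\]
Since $S$ is exponentially large in $n$, \eqref{eq:above} shows that the right-hand side is at least
\[
\frac{s(1-s)}{s+(1-z)/(2z-1)}-O(n^{-2}),
\]
with a constant depending only on $\eps$. As a function of $z$, the fraction is increasing, equals $\eps$ at $z=q$, and has positive derivative there. Since $z\ge q+1/n$, the error exceeds $\eps$ with probability tending to one. So the estimator fails for some fixed $B$. Finally, $S\ge e^{nH(z)}/(n+1)$ and $H(z)=H(q)-O(1/n)$, whence $S/n^2\ge n^{-4}M_\eps$ for large $n$.
\end{proof}

\section{Proofs of Section \ref{sec:reduction}}

\begin{proof}[Proof of Lemma \ref{lem:crps}]
The first claim holds because conditional expectations minimize mean squared error. For the second, let $f_t=\one_{\{h>t\}}$ and $\pi_t'=\E(f_t\mid W')$. As $f_t(x)$ is binary,
\[
\E|f_t(x)-\pi'_t(x)|=2\,\E\big[\pi'_t(x)\{1-\pi'_t(x)\}\big].
\]
We have $h-\E(h\mid W')=\int_0^\infty(f_t-\pi'_t)\diff t$. By the triangle inequality, the left-hand side of the claim is at most $\int_0^\infty V(\{h>t\}\mid W')\diff t$. The first claim and \eqref{eq:crps} finish the proof.
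\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:side}]
Fix a random $p\in\M$ with finitely many values, and its statistic $W$. Given $p$, let $Z_1,\dots,Z_N$ be independent with law $p$, and write $Z^k=(Z_1,\dots,Z_k)$. The chain rule for mutual information gives
\[
\sum_{k=0}^{N-1}I(W;Z_{k+1}\mid Z^k)=I(W;Z^N)\le L .
\]
Choose $k$ for which the summand is at most $L/N$. The law of $Z_{k+1}$ given $Z^k$ is $\hat p=\E(p\mid Z^k)$, which lies in $\M$. Its law given $(W,Z^k)$ is $\bar p=\E(p\mid W,Z^k)$. So the summand is the expected Kullback--Leibler divergence of $\bar p$ from $\hat p$, and the inequalities of Pinsker and Jensen yield $\E\,\TV(\bar p,\hat p)\le\sqrt{L/(2N)}$.

By \eqref{eq:round}, $\sum_x|p^+(x)-p(x)|\le2/n$. Lemma \ref{lem:crps}, with $h=p^+$ and $W'=(W,Z^k)$, therefore gives
\[
\E\,\TV(p,\bar p)\le R(p^+\mid W)+\frac2n\le r+\frac2n .
\]
Thus every finitely supported prior admits an $\M$-valued estimator with average risk at most $\rho=r+2/n+\sqrt{L/(2N)}$.

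The maps $\XX^N\to\M$ form a compact convex set, on which the risk at each $p$ is continuous and convex. For a continuous convex--concave function on a product of compact convex sets, minimum and maximum may be interchanged \citep{Sion}. Applying this to the priors on a finite subset of $\M$, we find an estimator with risk at most $\rho$ on that subset. The closed sets $\{\hat p:\E_p\TV(\hat p,p)\le\rho\}$, $p\in\M$, thus have the finite intersection property. By compactness, they have a common element.
\end{proof}

\section{Proofs of Section \ref{sec:upper}}

\begin{proof}[Proof of Lemma \ref{lem:refine}]
Let $W_0$ be constant. Given $W_j$, keep each cell on which the conditional law is stable. Split every other cell according to a statistic that witnesses its instability. This defines $W_{j+1}$, and $W_T$ has at most $e^{LT}$ values. Let $\theta_j$ be the total probability of the unstable cells of $W_j$. It is nonincreasing in $j$, since stable cells are never split. By orthogonality of martingale increments,
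\[
\E\|\E(f\mid W_{j+1})\|^2-\E\|\E(f\mid W_j)\|^2\ge\gamma\theta_j .
\]
All these second moments lie in $[0,m]$. Summing over $j<T$ gives $T\gamma\theta_T\le m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spectral}]
We first show, by the pairing argument familiar from Khintchine's inequality, that
\begin{equation}\label{eq:trace}
\operatorname{tr}A^{2k}\le|X|\,(2k-1)!!,\qquad k\ge1 .
\end{equation}
Fix $x_0\in X$. In a closed walk $x_0,x_1,\dots,x_{2k}=x_0$, each coordinate is flipped an even number of times. So the $2k$ steps can be paired in such a way that paired steps flip the same coordinate. Fix one of the $(2k-1)!!$ pairings, and label each pair by a coordinate. The labels determine a closed walk. Call the earlier step of each pair opening and the later one closing. By the Cauchy--Schwarz inequality,
\[
\sum_{\text{labels}}\prod_{i=1}^{2k}A(x_{i-1},x_i)\le\Big(\sum_{\text{labels}}\ \prod_{i\text{ opening}}A(x_{i-1},x_i)^2\Big)^{1/2}\Big(\sum_{\text{labels}}\ \prod_{i\text{ closing}}A(x_{i-1},x_i)^2\Big)^{1/2}.
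\]
At an opening step $i$, the point $x_{i-1}$ depends only on the labels of pairs opened earlier. Summing out the labels in the reverse order of opening, and using $\sum_yA(x,y)^2\le1$ each time, bounds the first sum by one. The same argument for the reversed walk bounds the second sum by one. As $A$ is nonnegative, $A^{2k}(x_0,x_0)\le(2k-1)!!$, which proves \eqref{eq:trace}.

Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $A$ with eigenvalue greater than $\lambda$, and let $d$ be its rank. Take $k=\lfloor\lambda^2/2\rfloor$ in \eqref{eq:trace} and use $(2k-1)!!\le\sqrt2\,(2k/e)^k$ to obtain
\[
d\le\sqrt2\,|X|\Big(\frac{2k}{e\lambda^2}\Big)^k\le\sqrt2\,|X|e^{-k}\le4|X|e^{-\lambda^2/2}\le\frac{L}{2n}.
\]

By homogeneity, we may assume $b=1$. Let $v_1,\dots,v_d$ be an orthonormal basis of the range of $\Pi$, and let $Y=(\lfloor2^n\langle uf,v_i\rangle\rfloor)_{i\le d}$. Since $|\langle uf,v_i\rangle|\le2^{n/2}$, the statistic $Y$ has at most $e^{2nd}\le e^L$ values. Given $Y$, each $\langle g,v_i\rangle$ lies in an interval of length $2^{-n}$. Stability now gives
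\[
\E\|\Pi g\|^2\le\E\|\Pi\,\E(g\mid Y)\|^2+d\,4^{-n}\le\E\|\E(f\mid Y)-\pi\|^2+1\le2\gamma .
\]
The row sums of $A$ are at most $\sqrt n$, and hence so are its eigenvalues. Therefore $\langle g,Ag\rangle\le\lambda\|g\|^2+\sqrt n\,\|\Pi g\|^2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:level}]
Let $\xi$ have distribution proportional to $\omega$, and let $z=\E|\xi|/n$. By assumption, the entropy of $\xi$ is at least $n(H(q)+\delta)$. By subadditivity of entropy and concavity of $H$, it is at most $nH(z)\le n\{H(q)+\Lambda(q-z)\}$. Hence $z\le q-\delta/\Lambda$. The sum over edges equals $\sum_x\omega(x)(2|x|-n)=n(2z-1)\sum_x\omega(x)$.
\end{proof}

For Proposition \ref{prop:variance}, we need an elementary inequality and a bound for stable laws. Let $\varphi(a)=\min(1,4a)$.

\begin{lem}\label{lem:edge}
For $a,b\in[0,1]$, it holds that $1-a-b+20ab\ge(1-a)\varphi(a)+(1-b)\varphi(b)$.
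\end{lem}

\begin{proof}
If $a\ge1/4$, then $\varphi(a)=1$ and $20ab-b\ge4b\ge(1-b)\varphi(b)$. The case $b\ge1/4$ is symmetric. If $a,b\le1/4$, put $w=a+b$. The difference between the two sides is $(1-w)(1-4w)+12ab$, which is nonnegative for $w\le1/4$. For $w>1/4$, the inequality $(1/4-a)(1/4-b)\ge0$ gives $12ab\ge\frac34(4w-1)\ge(1-w)(4w-1)$.
\end{proof}

\begin{lem}\label{lem:stable}
Let $\eps\in(0,1/200]$, $n\ge3600$ and $m\ge nM_\eps$. Suppose that $|U|=m$ almost surely and that the law of $U$ is $(n^3M_\eps,m/n^2)$-stable. Then
\[
\sum_x\pi(x)\{1-\pi(x)\}\le\Big(\eps+\frac3n\Big)m .
\]
\end{lem}

\begin{proof}
Write $q=q_\eps$, $M=M_\eps$, $L=n^3M$ and $\gamma=m/n^2\ge1$. Define $\delta$ and $\delta_0$ by $m=e^{n\delta}M$ and $2^n=e^{n\delta_0}M$. By \eqref{eq:kappa} and \eqref{eq:entropy},
\[
1/n\le\delta\le\delta_0\le4\eps^2\le10^{-4}.
\]
Let $\sigma^2(x)=\pi(x)\{1-\pi(x)\}$ and $X_0=\{x:1/4\le\pi(x)\le3/4\}$. Let $V_0$ and $V_1$ be the sums of $\sigma^2$ over $X_0$ and over its complement, and $V=V_0+V_1$. Since $\sum_x\pi(x)=m$, we have $|X_0|\le4m$. Also $|X_0|\le\frac{16}3V_0$.

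For an edge $e=(x,y)$, we have $f(x)f(y)=f(x)$. Hence the covariance of $f(x)$ and $f(y)$ is
\[
c_e=\pi(x)\{1-\pi(y)\}\in[0,1/4].
\]
For $j=0,1,2$, let $\Gamma_j$ be the sum of $c_e$ over the edges with exactly $j$ endpoints outside $X_0$. We bound these three sums with Lemma \ref{lem:spectral}.

\emph{Edges outside $X_0$.} Let $A$ equal $n^{-1/2}$ on the edges counted in $\Gamma_2$ and zero elsewhere. Take $X=\XX$, $u=\one_{\XX\setminus X_0}$ and $\lambda=\sqrt{2n\delta_0}$. Then $8n|X|e^{-\lambda^2/2}=8nM\le L$. The lemma gives $2\Gamma_2/\sqrt n\le\lambda V_1+2\sqrt n\,\gamma$, so
\begin{equation}\label{eq:G2}
\Gamma_2\le n\sqrt{\delta_0/2}\,V_1+n\gamma\le\frac{nV_1}{120}+n\gamma .
\end{equation}

\emph{Edges with one endpoint in $X_0$.} From now on, let $\lambda=\sqrt{2n\delta}$. Let $A$ equal $n^{-1/2}$ on the edges counted in $\Gamma_1$ and zero elsewhere. Let $X$ consist of $X_0$ and its neighbors. Then $|X|\le4(n+1)m$, and $8n|X|e^{-\lambda^2/2}\le32n(n+1)M\le L$. Put $t=120\sqrt{\delta/2}$, which lies in $[n^{-1/2},1]$. Take $u=t$ on $X_0$ and $u=1$ elsewhere. The lemma gives $2t\Gamma_1/\sqrt n\le\lambda(t^2V_0+V_1)+2\sqrt n\,\gamma$, so
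\begin{equation}\label{eq:G1}
\Gamma_1\le60n\delta V_0+\frac{nV_1}{120}+n^{3/2}\gamma .
\end{equation}

\emph{Edges inside $X_0$.} In the graph induced on $X_0$, repeatedly delete vertices of degree less than $64\lambda^2$. This removes at most $64\lambda^2|X_0|$ edges. Let $E'$ be the set of remaining edges and $d(x)$ the degree of $x$ in $E'$. Define $A(x,y)=\max\{d(x),d(y)\}^{-1/2}$ on $E'$ and $A=0$ elsewhere. This matrix is admissible on $X_0$, and $8n|X_0|e^{-\lambda^2/2}\le L$. Take $u=\sqrt d\le\sqrt n$. On $E'$, we have $c_e\ge1/16$, and both degrees are at least $64\lambda^2$. Therefore
\[
\E\langle g,Ag\rangle=2\sum_{e=(x,y)\in E'}\sqrt{\min\{d(x),d(y)\}}\;c_e\ge\lambda|E'|,\qquad
\E\|g\|^2=\sum_xd(x)\sigma^2(x)\le\frac{|E'|}2 .
\]
The lemma gives $\lambda|E'|/2\le2n^{3/2}\gamma$, and so $|E'|\le4n^{3/2}\gamma$. Consequently,
\begin{equation}\label{eq:G0}
\Gamma_0\le\tfrac14\big(128n\delta|X_0|+|E'|\big)\le171n\delta V_0+n^{3/2}\gamma .
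\end{equation}

Let $\Gamma=\Gamma_0+\Gamma_1+\Gamma_2$. Adding \eqref{eq:G2}--\eqref{eq:G0}, and using $60\sqrt n\,\gamma\le m/n$ for $n\ge3600$, we get
\begin{equation}\label{eq:G}
\frac{20\,\Gamma}{n}\le4620\,\delta V_0+\frac{V_1}3+\frac mn .
\end{equation}

\emph{Comparison with the boundary.} Let $B=\sum_{e=(x,y)}\{\pi(y)-\pi(x)\}$. Apply Lemma \ref{lem:edge} on each edge with $a=\pi(x)$ and $b=1-\pi(y)$, so that $1-a-b=\pi(y)-\pi(x)$ and $ab=c_e$. A point $x$ is the lower endpoint of $n-|x|$ edges and the upper endpoint of $|x|$ edges. Writing $z=|x|/n$ and $\pi=\pi(x)$, we obtain
\[
\frac{B+20\,\Gamma}{n}\ge\sum_xs(x),\qquad s(x)=(1-z)(1-\pi)\varphi(\pi)+z\pi\varphi(1-\pi)\ge0 .
\]
Suppose that $1-q\le z\le q$. If $x\in X_0$, the Cauchy--Schwarz inequality gives
\[
s(x)=\Big(\frac{1-z}{\pi}+\frac{z}{1-\pi}\Big)\sigma^2(x)\ge\big(\sqrt{1-z}+\sqrt z\big)^2\sigma^2(x)\ge\kappa\,\sigma^2(x).
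\]
If $\pi<1/4$, then $s(x)\ge(4-3z)\sigma^2(x)$. If $\pi>3/4$, then $s(x)\ge(1+3z)\sigma^2(x)$. Both factors are at least $4-3q\ge\kappa+1/3$, since $q\le0.505$ and $\kappa\le2$. By \eqref{eq:entropy} and symmetry, at most $2M\le2m/n$ points have $z\notin[1-q,q]$, and each has $(\kappa+1/3)\sigma^2(x)\le1$. Hence
\[
\frac{B+20\,\Gamma}{n}\ge\kappa V_0+\Big(\kappa+\frac13\Big)V_1-\frac{2m}n .
\]
Together with \eqref{eq:G}, this yields
\begin{equation}\label{eq:Blow}
\frac Bn\ge(\kappa-4620\,\delta)V-\frac{3m}n .
\end{equation}

On the other hand, Lemma \ref{lem:level} with $\omega=\pi$ and \eqref{eq:kappa} give $B/n\le(\kappa\eps-2\delta/\Lambda)m$. Here $\Lambda\le(2q-1)/(1-q)\le5\eps$, so $4620\,\eps\Lambda\le23100\,\eps^2\le2$. Thus
\begin{equation}\label{eq:Bup}
\frac Bn\le(\kappa-4620\,\delta)\,\eps m .
\end{equation}
Since $\kappa-4620\,\delta\ge1$, the claim follows from \eqref{eq:Blow} and \eqref{eq:Bup}.
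\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:variance}]
If $|U|<nM_\eps$, let $W$ reveal $U$. There are at most $\exp(n^2M_\eps)$ such sets, and they leave no conditional variance. Otherwise, let $W$ reveal $m=|U|$, together with the statistic of Lemma \ref{lem:refine} for the law of $U$ given $|U|=m$, with $L=n^3M_\eps$, $\gamma=m/n^2$ and $T=n^3$. In total, $W$ has at most $\exp(n^2M_\eps)+2^n\exp(n^6M_\eps)\le\exp(2n^6M_\eps)$ values.

Given $|U|=m\ge nM_\eps$, the conditional law of $U$ given $W$ is stable with probability at least $1-1/n$. In that case, Lemma \ref{lem:stable} bounds the sum of the conditional variances by $(\eps+3/n)m$. In every case, this sum is at most $m$. Taking expectations proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
For $|U|\le M$, we take $\omega=\one_U$. Now fix $m>M$, and let $\delta_0=\log2-H(q)\le\beta^2$. Put
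\[
\tau=(\beta M2^{-n})^2,\qquad b=\tau^{-1/4},\qquad\gamma=\beta m/b^2,\qquad L=8n2^ne^{-n/8},\qquad T=\lceil4b^2/\beta\rceil .
\]
For large $n$, we have $\gamma\ge\beta^2M^22^{-n}\ge1$ and $LT\le40n\beta^{-2}Me^{2n\delta_0-n/8}\le M$.

\emph{Stable laws.} Suppose that $|U|=m$ almost surely and that the law of $U$ is $(L,\gamma)$-stable. Let $\omega=\sqrt{\pi+\tau}$, $S=\sum_x\omega(x)$, $u=\omega^{-1/2}\le b$ and $g=u(f-\pi)$. We have $\pi/\omega\ge\omega-\sqrt\tau$, $\pi^2/\omega\le\pi$ and $2^n\sqrt\tau\le\beta m$. Hence
\[
\E\|g\|^2=\sum_x\frac{\pi(x)\{1-\pi(x)\}}{\omega(x)}\ge S-(1+\beta)m .
\]
Apply Lemma \ref{lem:spectral} with $X=\XX$, $\lambda=\sqrt n/2$ and $A=n^{-1/2}$ on all edges. This gives
\begin{equation}\label{eq:dirlow}
\sum_{e=(x,y)}\E\{g(y)-g(x)\}^2=n\,\E\|g\|^2-\sqrt n\,\E\langle g,Ag\rangle\ge\frac n2\{S-(1+5\beta)m\}.
\end{equation}
For a single edge, we bound the variance by the second moment and use $f(x)\le f(y)$ to get
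\begin{align*}
\E\{g(y)-g(x)\}^2&\le\E\{u(y)f(y)-u(x)f(x)\}^2\\
&=\frac{\pi(y)-\pi(x)}{\omega(y)}+\pi(x)\{u(x)-u(y)\}^2\le3\{\omega(y)-\omega(x)\}.
\end{align*}
Indeed, the first term equals $\{\omega(y)^2-\omega(x)^2\}/\omega(y)\le2\{\omega(y)-\omega(x)\}$. Since $\pi(x)\le\omega(x)^2\le\omega(x)\omega(y)$, the second is at most $(\sqrt{\omega(y)}-\sqrt{\omega(x)})^2\le\omega(y)-\omega(x)$.

As $\pi\sqrt{1+\tau}\le\omega\le\sqrt{1+\tau}$, we have $S\ge m\max_x\omega(x)$. So Lemma \ref{lem:level} applies to $\omega$ with $\delta=0$, and the left-hand side of \eqref{eq:dirlow} is at most $3\beta nS$. It follows that $(1-6\beta)S\le(1+5\beta)m$, and thus $S\le(1+12\beta)m$.

Consider the nonnegative random variable
\[
\Phi=\sum_x\frac{\{f(x)-\omega(x)\}^2}{\omega(x)}=S+\sum_{x\in U}\frac1{\omega(x)}-2m .
\]
Since $\pi/\omega\le\omega$, we have $\E\Phi\le2(S-m)\le24\beta m$. By Markov's inequality, \eqref{eq:cover} holds with probability at least $3/4$.

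\emph{Covering.} Let $\mathcal F$ be a nonempty family of upper sets of size $m$, and let $U$ be uniform on $\mathcal F$. Lemma \ref{lem:refine} splits this law into at most $e^{LT}\le e^M$ cells, and the stable ones have total probability at least $3/4$. Taking one function $\omega$ for each stable cell, we satisfy \eqref{eq:cover} for at least a fraction $9/16>1/2$ of $\mathcal F$.

Start with all upper sets of size $m$, and repeat this step on those not yet covered. There are at most $2^{2^n}$ of them, so $2^n+1$ rounds suffice. Summing over $m$ and including the small sets, we use at most $2^n(2^n+1)e^M+(2^n+1)^M\le e^{nM}$ functions for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
Split each point $x$ into $k_x$ pieces, and send each sample equal to $x$ to one of these pieces uniformly at random. This turns $Q$ into the uniform distribution on $K$ pieces and $p$ into a distribution $(a_i)_{i\le K}$ with
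\[
\sum_i(1/K-a_i)_+=\TV(p,Q),\qquad K\sum_i(a_i-1/K)^2=\chi^2(p\,\|\,Q).
\]
Let $D$ be the number of distinct pieces observed. Then $\E D=\sum_i\psi(a_i)$, where $\psi(a)=1-(1-a)^N$. With $D_0=K\psi(1/K)$,
\[
D_0-\E D=\sum_i\big\{\psi(1/K)+\psi'(1/K)(a_i-1/K)-\psi(a_i)\big\}.
\]
We have $0\le-\psi''\le N^2$ on $[0,1]$. On $[0,1/K]$, also $-\psi''\ge N(N-1)(1-N/K)\ge N^2/4$. Taylor's formula and the Cauchy--Schwarz inequality give
\[
\frac{N^2}{8K}\,\TV(p,Q)^2\le\frac{N^2}8\sum_i(1/K-a_i)_+^2\le D_0-\E D\le\frac{N^2}{2K}\,\chi^2(p\,\|\,Q).
\]
Put $t=N^2\eps^2/(128K)$. Then $D_0-\E D\le2t$ if $\chi^2(p\,\|\,Q)\le\eps^2/32$, and $D_0-\E D\ge4t$ if $\TV(p,Q)\ge\eps/2$. We accept if $D\ge D_0-3t$.

Changing one of the $N$ independent pieces changes $D$ by at most one. By the bounded differences inequality \citep{McD}, each one-sided deviation of $D$ from its mean by at least $t$ has probability at most $\exp(-2t^2/N)=\exp\{-N^3\eps^4/(8192K^2)\}$.
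\end{proof}

\end{document}
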